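\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand*{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{discussion}[theorem]{Discussion}
\newtheorem{example}[theorem]{Example}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\ev}{\operatorname{ev}}
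\newcommand{\Int}{\operatorname{int}}
\newcommand{\up}{{\uparrow}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Ideal lattices and subhomogeneous approximation]{The Ideal Lattice Can Obstruct Homogeneous Approximation, but Never Subhomogeneous Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The primitive ideal space of a separable $C^*$-algebra is second countable, locally compact and sober. Bratteli and Elliott determined which of these spaces come from AF algebras. We settle the same problem for approximately subhomogeneous algebras, and for algebras of stable rank one. Every such space occurs, building blocks of dimension one suffice, and the algebra can be chosen unital when the space is compact. Homogeneous building blocks do not suffice: the unit interval with one extra point gives a space that belongs to no AH algebra.

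The proof has a topological half and an algebraic half. We first cover the space by a one-dimensional Hausdorff space made of intervals, each running upwards in the specialisation order. We then enlarge the algebra of functions on this cover, one relation between ideals at a time, while keeping its irreducible representations indexed by the same set.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Motivation from Operator Algebras}
The closed ideals of a $C^*$-algebra $A$ correspond to the open subsets of its primitive ideal space $\Prim(A)$. For commutative $A$, Gelfand duality tells us which spaces arise, and the space determines the algebra. For general $A$, the space is rarely Hausdorff and much is forgotten. If $A$ is separable, then $\Prim(A)$ is still second countable, locally compact and sober. Following Kirchberg \cite{KirDini}, we call a space with these three properties a \emph{Dini space}.

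Structural hypotheses on $A$ can restrict $\Prim(A)$ further. The model result is due to Bratteli and Elliott \cite{Bratteli,BE}: a Dini space comes from an AF algebra exactly when it has a base of compact open sets. AF algebras are limits of finite-dimensional algebras, and the next two classes of inductive limits are obtained by enlarging the building blocks. An \emph{AH algebra} is a limit of finite direct sums of homogeneous algebras. An \emph{ASH algebra} is a limit of subhomogeneous algebras, i.e.\ of algebras whose irreducible representations have bounded finite dimension. In another direction, AF algebras have \emph{stable rank one}, meaning that the invertibles are dense in the unitisation.

\begin{question}\label{qn:main}
Which Dini spaces are primitive ideal spaces of ASH algebras? Which come from separable algebras of stable rank one? Could one always use an AH algebra instead?
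\end{question}

Some spaces without compact open sets have long been known to occur. Mortensen \cite{Mortensen} and R{\o}rdam \cite{Rordam} studied AH algebras whose ideal lattice is the chain $[0,1]$. Kirchberg and R{\o}rdam \cite{KR} found AH decompositions for the separable, stable, nuclear, strongly purely infinite algebras that are homotopic to zero in an ideal-preserving way. Among type I algebras, Clark, an Huef and Raeburn \cite{CHR} realised the locally Hausdorff Dini spaces by Fell algebras.

The closest general result is that of Harnisch and Kirchberg \cite{HK}. Combined with \cite{KR}, it says that a Dini space $X$ comes from a separable nuclear algebra if and only if the lattice of open sets of $X$ embeds, preserving all joins and all meets, into that of a locally compact Polish space. This leaves two things undone. First, it does not say whether every Dini space admits such an embedding. (We understand that Kirchberg announced a positive answer for coherent spaces, and we know of no published answer in general.) Second, the algebras it produces are strongly purely infinite Cuntz--Pimsner algebras; see \cite{KS}. Such an algebra is neither ASH nor of stable rank one as soon as it has a simple subquotient. Question~\ref{qn:main} therefore calls for a different construction.

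\subsection{The View from Domain Theory}
A non-Hausdorff space carries a \emph{specialisation order}, in which $x\le y$ means that $x$ lies in the closure of $\{y\}$. The simplest example to keep in mind is the interval $(0,1]$ with its one-sided topology, whose open sets are the intervals $(r,1]$. It is the primitive ideal space of R{\o}rdam's algebra, and it can be recovered from the Euclidean interval together with its order: its open sets are the upper closures of the Euclidean ones.

We shall present every Dini space $X$ in a similar way. In place of one interval we use a closed subspace
\[
Q\subseteq \N\times\{0,1\}^{\N}\times(0,1],
\]
which one may picture as a comb with teeth of varying lengths. It comes with a map $\pi\colon Q\to X$ that increases along each tooth, and the open sets of $X$ are the upper closures of images of open sets of $Q$. The existence of $\pi$ rests on the Hofmann--Mislove theorem, from the theory of continuous lattices \cite{HM,CLD}.

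The two directions in $Q$ do different jobs. The teeth let an open set be exhausted continuously by compact ones, which compensates for the lack of compact open sets. The horizontal slices are totally disconnected, so that choices can be made continuously along them. There are also infinitely many disjoint slices, and so an inductive construction can always move to one that it has not yet disturbed.

\subsection{Results}\label{sec:results}

\begin{convention}
Compact spaces need not be Hausdorff. \emph{Locally compact} means that every point has a base of compact neighbourhoods. Ideals are closed and two-sided, and $\dim$ denotes covering dimension.
\end{convention}

Our first theorem answers the first two parts of Question~\ref{qn:main}. Topological dimension is recalled in Section~\ref{sec:subhom}.

\begin{maintheorem}\label{thm:A}
Let $X$ be a Dini space. Then $X\cong\Prim(A)$ for a $C^*$-algebra
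\[
A=\overline{\textstyle\bigcup_{n} A_n},\qquad A_0\subseteq A_1\subseteq\cdots,
\]
where each $A_n$ is separable and subhomogeneous, of topological dimension at most one. In particular, $A$ has stable rank one and decomposition rank at most one. If $X$ is compact, then $A$ and the $A_n$ can be chosen to have a common unit.
\end{maintheorem}

\begin{corollary}\label{cor:lattice}
Every separable $C^*$-algebra has the same ideal lattice as some ASH algebra of stable rank one. Among the separable algebras with a given primitive ideal space $X$, the least decomposition rank is $0$ if $X$ has a base of compact open sets, and $1$ otherwise.
\end{corollary}

The second assertion uses \cite{BE}, together with the fact that a separable algebra has decomposition rank zero exactly when it is AF \cite{KW}. Notice that the dimension of $X$ plays no role. For example, the Hilbert cube is the primitive ideal space of a unital algebra of stable rank one.

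The third part of Question~\ref{qn:main} has a negative answer.

\begin{maintheorem}\label{thm:B}
There is a compact Dini space which is not the primitive ideal space of any inductive limit of $C^*$-algebras with Hausdorff primitive ideal spaces. In particular, it is not the primitive ideal space of an AH algebra.
\end{maintheorem}

Section~\ref{sec:prelim} collects background and proves a splitting lemma for functions on $X$. Section~\ref{sec:combs} constructs the comb, and Section~\ref{sec:limits} turns it into the algebra of Theorem~\ref{thm:A}. Neither section uses \cite{HK} or any classification theorem. Section~\ref{sec:AH} proves Theorem~\ref{thm:B}, and Section~\ref{sec:final} discusses what remains.

\section{Preliminaries}\label{sec:prelim}

\subsection{Dini Spaces}
A space is \emph{sober} if every irreducible closed set is the closure of a unique point. Equivalently, every completely prime filter of open sets consists of the open neighbourhoods of a unique point. A sober space is determined by its lattice of open sets.

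Open sets are upper sets for the specialisation order. For $S\subseteq X$, the set
\[
\up S:=\{y\in X\mid x\le y\text{ for some }x\in S\}
\]
is the intersection of all open sets containing $S$. We call $S$ \emph{saturated} if $S=\up S$. If $S$ is compact, then so is $\up S$.

\begin{fact}[{\cite{HM}, \cite[\S II-1]{CLD}}]\label{fact:HM}
Let $K_0\supseteq K_1\supseteq\cdots$ be compact saturated subsets of a sober space, with intersection $K$. Then $K$ is compact, and every open set containing $K$ contains some $K_n$. In particular, $K$ is non-empty if every $K_n$ is.
\end{fact}

\begin{fact}[{\cite[Chapter 3]{Dixmier}}]\label{fact:prim}
Let $A$ be a $C^*$-algebra and $a\in A$. Write $a(x)$ for the image of $a$ in $A/x$, where $x\in\Prim(A)$.
\begin{enumerate}[label=(\roman*)]
\item The function $x\mapsto\|a(x)\|$ is lower semicontinuous, and $\{x\mid\|a(x)\|\ge t\}$ is compact for $t>0$. The function is continuous if $\Prim(A)$ is Hausdorff.
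\item If $A$ is separable, then $\Prim(A)$ is a Dini space.
\end{enumerate}
\end{fact}

\subsection{Dini Functions}
Fix a Dini space $X$. The next definition abstracts Fact~\ref{fact:prim}(i); compare \cite{KirDini}.

\begin{definition}
A \emph{Dini function} is a lower semicontinuous function $f\colon X\to[0,1]$ such that $\{f\ge t\}$ is compact for every $t>0$.
\end{definition}

The sets $\{f\ge t\}$ are intersections of open sets, and hence saturated. If $f,g$ are Dini functions and $r\in[0,1]$, then so are $\max(f,g)$, $rf$ and $\min(f,r)$. Urysohn's argument supplies many examples.

\begin{lemma}\label{lem:urysohn}
If $K\subseteq O\subseteq X$ with $K$ compact and $O$ open, then some Dini function equals $1$ on $K$ and $0$ outside $O$.
\end{lemma}

\begin{proof}
By local compactness, choose compact saturated sets $K_r$, for dyadic $r\in[0,1]$, with $K\subseteq K_1$, $K_0\subseteq O$, and $K_s\subseteq\Int K_r$ whenever $r<s$. Put $f(x):=\sup\{r\mid x\in K_r\}$, where $\sup\emptyset=0$. Then $\{f>t\}=\bigcup_{r>t}\Int K_r$ is open for $t\geq 0$. For $t>0$, the set $\{f\ge t\}=\bigcap_{r<t}K_r$ is compact by Fact~\ref{fact:HM}.
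\end{proof}

The intersection of two compact saturated sets need not be compact, so the minimum or product of two Dini functions need not be a Dini function. We therefore cannot localise a Dini function by cutting it off. The following lemma is our substitute.

\begin{lemma}[Splitting Lemma]\label{lem:split}
Let $f$ be a Dini function, let $0<r<1$, and let $U_0,U_1$ be open sets with $\{f>r\}\subseteq U_0\cup U_1$. Then there are Dini functions $g_0,g_1$ such that
\[
\max(g_0,g_1)=f\qquad\text{and}\qquad\{g_i>r\}\subseteq U_i\quad(i=0,1).
\]
\end{lemma}

\begin{proof}
We first split $f$ approximately, and then correct the error.

\subsubsection*{Step 1: Approximate splitting}
Let $v_0,v_1\colon X\to[0,1]$ be lower semicontinuous with $\max(v_0,v_1)\ge f$, and let $m\ge2$. We claim that there are Dini functions $k_i\le v_i$ with $\max(k_0,k_1)\ge f-2/m$.

For $1\le j<m$, the compact set $\{f\ge(j+1)/m\}$ is covered by the two open sets $\{v_i>j/m\}$. By local compactness, it is covered by two compact sets $C_{ij}\subseteq\{v_i>j/m\}$. Lemma~\ref{lem:urysohn} gives Dini functions $k_{ij}$ equal to $1$ on $C_{ij}$ and to $0$ outside $\{v_i>j/m\}$. Then $k_i:=\max_j\frac{j}{m}k_{ij}$ has the required properties.

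\subsubsection*{Step 2: Successive corrections}
Put $u_i:=\min\bigl(f,\max(r,1_{U_i})\bigr)$, which is lower semicontinuous. We construct Dini functions $g_i^n$, for $n\ge0$, such that
\[
\min(f,r)\le g_i^n\le u_i,\qquad\max(g_0^n,g_1^n)\ge f-2^{-n},\qquad g_i^n\le g_i^{n+1}\le g_i^n+2^{-n}.
\]
Start with $g_i^0:=\min(f,r)$. Given the $g_i^n$, set $v_i:=\min(u_i,g_i^n+2^{-n})$. At each $x\in X$, one of the $v_i$ takes the value $f(x)$:
\begin{itemize}
\item If $f(x)\le r$, either index will do.
\item If $r<f(x)\le r+2^{-n}$, choose $i$ with $x\in U_i$. Then $u_i(x)=f(x)$ and $g_i^n(x)\ge r$.
\item If $f(x)>r+2^{-n}$, choose $i$ with $g_i^n(x)\ge f(x)-2^{-n}$. Then $u_i(x)>r$, so $x\in U_i$ and $u_i(x)=f(x)$.
\end{itemize}
Step 1 now gives Dini functions $k_i\le v_i$ with $\max(k_0,k_1)\ge f-2^{-n-1}$. Put $g_i^{n+1}:=\max(g_i^n,k_i)$.

\subsubsection*{Step 3: The limit}
The function $g_i:=\sup_ng_i^n$ is lower semicontinuous and satisfies $g_i\le u_i$. Hence $\{g_i>r\}\subseteq U_i$ and $\max(g_0,g_1)=f$. For $t>0$,
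\[
\{g_i\ge t\}=\bigcap_n\{g_i^n\ge t-2^{1-n}\}.
\]
The sets on the right decrease with $n$, and are compact and saturated once $2^{1-n}<t$. By Fact~\ref{fact:HM}, $g_i$ is a Dini function.
\end{proof}

\subsection{Subhomogeneous Algebras}\label{sec:subhom}
The \emph{topological dimension} of a separable subhomogeneous algebra $B$ is the supremum of $\dim Y$ over the locally closed Hausdorff subsets $Y\subseteq\Prim(B)$; see \cite{BP}.

\begin{fact}\label{fact:rank}\hfill
\begin{enumerate}[label=(\roman*)]
\item A separable subhomogeneous algebra of topological dimension at most one has stable rank one \cite{Brown} and decomposition rank at most one \cite{Winter}.
\item Both properties pass to inductive limits \cite{Rieffel,KW}.
\end{enumerate}
\end{fact}

For a Hilbert $B$-module $E$, we write $\calL(E)$ and $\calK(E)$ for the adjointable and the compact operators. A representation $\eps$ of $B$ on $\calH$ induces a representation $y\mapsto y\otimes1$ of $\calL(E)$ on $E\otimes_\eps\calH$. If $E$ is full, induction gives a bijection between the classes of irreducible representations of $B$ and of $\calK(E)$, and a homeomorphism $\Prim(B)\cong\Prim(\calK(E))$ \cite[Chapter 3]{RW}.

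\section{Combs over a Dini Space}\label{sec:combs}

We begin by isolating the properties of the cover that Section~\ref{sec:limits} will use.

\begin{definition}[Comb]\label{def:comb}
Let $Q$ be a second countable locally compact Hausdorff space with $\dim Q\le1$. Suppose we are given a continuous map $\pi\colon Q\to X$, and a family of pairwise disjoint closed subsets of $Q$, called \emph{slices}. For open sets $D,V\subseteq Q$, write $D\rightsquigarrow V$ if:
\begin{itemize}
\item $D$ is relatively compact, and its boundary meets no slice; and
\item for infinitely many slices $L$, there are a compact set $Z\subseteq V\cap L$ and a continuous map $\rho\colon D\to Z$ with $\pi(\rho(d))\le\pi(d)$ for all $d\in D$.
\end{itemize}
We call $Q$ a \emph{comb over $X$} if the following hold.
\begin{enumerate}[label=(C\arabic*)]
\item If $O,O'\subseteq X$ are open and $O\not\subseteq O'$, then $\pi(q)\in O\setminus O'$ for some $q\in Q$.
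\item If $V\subseteq Q$ is open, then $\up\pi(V)$ is open in $X$.
\item If $V\subseteq Q$ is open and $\pi(q)\in\up\pi(V)$, then $q$ has an open neighbourhood $D$ with $D\rightsquigarrow V$.
\end{enumerate}
\end{definition}

Conditions (C1) and (C2) are a form of the hypothesis of Harnisch and Kirchberg \cite{HK}. Condition (C3) is what will keep our algebras subhomogeneous.

\begin{theorem}\label{thm:comb}
Every Dini space $X$ has a comb. If $X$ is compact, the comb can be chosen to contain a compact open set $P$ with $\up\pi(P)=X$.
\end{theorem}

\subsection{A Tree of Dini Functions}
The construction below is a continuous analogue of a Bratteli diagram, with Dini functions in the role of compact open sets.

\begin{construction}\label{cons:tree}
Fix a countable base $\mathcal B$ of $X$ that contains $\emptyset$ and is closed under finite unions. List the triples in $(\mathbb Q\cap(0,1))\times\mathcal B\times\mathcal B$ as $(r_n,U_{n,0},U_{n,1})_{n\ge0}$, each occurring infinitely often. By Lemma~\ref{lem:urysohn}, choose Dini functions $f_j$, for $j\in\N$, such that the sets $\{f_j>0\}$ form a base. If $X$ is compact, take $f_0=1$.

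A \emph{word of length $n$} is an element of $\N\times\{0,1\}^n$. Suppose $f_w$ has been defined for a word $w$ of length $n$. If $\{f_w>r_n\}\subseteq U_{n,0}\cup U_{n,1}$, let $f_{w0},f_{w1}$ be given by the Splitting Lemma~\ref{lem:split}, so that $\{f_{wi}>r_n\}\subseteq U_{n,i}$. Otherwise put $f_{w0}=f_{w1}=f_w$. In both cases,
\begin{equation}\label{eq:max}
f_w=\max(f_{w0},f_{w1}).
\end{equation}
Let $\Sigma:=\N\times\{0,1\}^\N$. Write $b|n$ for the initial word of length $n$ of $b\in\Sigma$, and $[w]\subseteq\Sigma$ for the compact open set of sequences extending $w$. Define
\[
Q:=\bigl\{(b,t)\in\Sigma\times(0,1]\;\big|\;\{f_{b|n}\ge t\}\neq\emptyset\text{ for all }n\bigr\}.
\]
We call $t$ the \emph{height} of $(b,t)$. The \emph{slices} are the sets $Q\cap(\Sigma\times\{t\})$ with $t$ irrational. A \emph{box} is a set $Q\cap([w]\times(r,s))$ with $0\le r<s$ rational. The boxes form a base of $Q$.
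\end{construction}

By Fact~\ref{fact:HM}, a non-zero Dini function attains its supremum. So $Q$ is cut out by the closed conditions $t\le\sup f_{b|n}$. It is therefore locally compact, with $\dim Q\le1$. Notice also that $(b,t)\in Q$ implies $(b,s)\in Q$ for $0<s\le t$.

\begin{lemma}\label{lem:pi}
There is a continuous map $\pi\colon Q\to X$ such that, for all $x\in X$,
\begin{equation}\label{eq:pi}
\pi(b,t)\le x\iff f_{b|n}(x)\ge t\text{ for all }n.
\end{equation}
In particular, $f_{b|n}(\pi(b,t))\ge t$ for all $n$, and $\pi(b,s)\le\pi(b,t)$ whenever $s\le t$.
\end{lemma}

\begin{proof}
Fix $(b,t)\in Q$ and put $K:=\bigcap_n\{f_{b|n}\ge t\}$. By Fact~\ref{fact:HM}, $K$ is non-empty, compact and saturated. It is also the intersection of the decreasing sets $\{f_{b|n}\ge t_n\}$, for any positive rationals $t_n$ increasing strictly to $t$. So for every open $O\supseteq K$ there is a rational $r\in(0,t)$ such that
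\begin{equation}\label{eq:trap}
\{f_{b|n}\ge r\}\subseteq O\qquad\text{for all large }n.
\end{equation}

Suppose that $K\subseteq O_0\cup O_1$ with $O_0,O_1$ open. By compactness, $K\subseteq U_0\cup U_1$ for some $U_i\in\mathcal B$ with $U_i\subseteq O_i$. Apply \eqref{eq:trap} to $U_0\cup U_1$, and take $n$ large with $(r_n,U_{n,0},U_{n,1})=(r,U_0,U_1)$. Then $f_{b|n}$ was split in Construction~\ref{cons:tree}, and so
\[
K\subseteq\{f_{b|(n+1)}>r\}\subseteq U_i\subseteq O_i\qquad\text{for some }i.
\]
Since $K$ is non-empty and compact, it follows that the open sets containing $K$ form a completely prime filter. By sobriety they are the open neighbourhoods of a point, which we call $\pi(b,t)$. As $K$ is saturated, $K=\up\pi(b,t)$. This is \eqref{eq:pi}.

Finally, let $\pi(b,t)\in O$ with $O$ open, and choose $r$ and $n$ as in \eqref{eq:trap}. If $(b',t')\in Q$ has $b'|n=b|n$ and $t'>r$, then $\pi(b',t')\in\{f_{b|n}\ge r\}\subseteq O$. Thus $\pi$ is continuous.
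\end{proof}

Because \eqref{eq:max} is an exact equality, we can descend the tree without losing any height.

\begin{lemma}[Selection Lemma]\label{lem:select}
Let $T$ be a totally disconnected compact metrisable space, $w$ a word and $t\in(0,1)$. Let $\zeta\colon T\to\{f_w>t\}\subseteq X$ be continuous. Then there is a continuous map
\[
\gamma\colon T\longrightarrow Q\cap([w]\times\{t\})
\]
with $\pi(\gamma(z))\le\zeta(z)$ for all $z\in T$.
\end{lemma}

\begin{proof}
Put $T_w:=T$. Suppose that $T_v$ is a clopen subset of $T$ on which $f_v\circ\zeta>t$. By \eqref{eq:max}, it is covered by the two open sets $\{f_{vi}\circ\zeta>t\}$. So we can partition it into clopen sets $T_{v0},T_{v1}$, possibly empty, with $f_{vi}\circ\zeta>t$ on $T_{vi}$. These partitions define a continuous map $\beta\colon T\to[w]$ with $f_{\beta(z)|n}(\zeta(z))>t$ for all $n$. Put $\gamma(z):=(\beta(z),t)$ and apply \eqref{eq:pi}.
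\end{proof}

\subsection{Verifying the Axioms}

\begin{proof}[Proof of Theorem~\ref{thm:comb}]
Steps 1 and 2 show that $Q$ is a comb. Step 3 adjoins a compact piece when $X$ is compact.

\subsubsection*{Step 1: Conditions (C1) and (C2)}
For a box $V=Q\cap([w]\times(r,s))$, we claim that
\begin{equation}\label{eq:box}
\up\pi(V)=\{f_w>r\}.
\end{equation}
The inclusion $\subseteq$ follows from \eqref{eq:pi}. Conversely, if $f_w(x)>r$, choose $t$ with $r<t<\min(s,f_w(x))$ and apply Lemma~\ref{lem:select} to the single point $x$. This proves \eqref{eq:box}, and (C2) follows by taking unions.

For (C1), let $x\in O\setminus O'$, and choose $j$ with $x\in\{f_j>0\}\subseteq O$. By \eqref{eq:box}, there is $q\in Q$ with $\pi(q)\in\{f_j>0\}$ and $\pi(q)\le x$. Since $O'$ is an upper set, $\pi(q)\notin O'$.

\subsubsection*{Step 2: Condition (C3)}
Let $q=(b,t)$ with $\pi(q)\in\up\pi(V)$. We may shrink $V$ to a box $Q\cap([w]\times(r,s))$, so that $f_w(\pi(q))>r$. Choose $r'$ with $r<r'<\min(s,f_w(\pi(q)))$. By continuity, there are $n$ and rationals $0<t_1<t<t_2$ such that $\pi$ maps $Q\cap([b|n]\times[t_1,t_2])$ into $\{f_w>r'\}$. Put
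\[
D:=Q\cap([b|n]\times(t_1,t_2)),\qquad T:=Q\cap([b|n]\times\{t_1\}).
\]
Then $D$ is relatively compact, and its boundary points have rational height. For each irrational $u\in(r,r')$, apply Lemma~\ref{lem:select} to $\pi|_T$ at height $u$. This gives $\gamma\colon T\to V$, whose image $Z$ is a compact subset of the slice at height $u$. Define $\rho(c,t'):=\gamma(c,t_1)$ for $(c,t')\in D$. Then
\[
\pi(\rho(c,t'))\le\pi(c,t_1)\le\pi(c,t').
\]
Hence $D\rightsquigarrow V$. The same holds for every smaller box of this form around $q$.

\subsubsection*{Step 3: A compact piece}
Suppose that $X$ is compact, so $f_0=1$. Let $Y:=Q\cap([0]\times[\frac14,1])$, let $T\subseteq Y$ be the set of points of height $\frac14$, and let $Y^\circ:=Y\setminus T$. Lemma~\ref{lem:select} gives a continuous map $\gamma\colon T\to Y$, with values at height $\frac12$, such that $\pi\circ\gamma\le\pi$. Let $P$ be the quotient of $Y$ obtained by identifying each $z\in T$ with $\gamma(z)$.

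The resulting equivalence relation is closed, so $P$ is compact and metrisable. The quotient map restricts to a continuous bijection $Y^\circ\to P$, and we use it to transfer heights, slices and the map $\pi$ to $P$. Since $P$ is a countable union of compact subsets of $Y^\circ$, we have $\dim P\le1$. By \eqref{eq:box}, $\up\pi(P)=X$. We claim that the disjoint union $Q\sqcup P$ is a comb.

To see that $\pi$ is continuous on $P$, let $O\subseteq X$ be open. The preimage in $Y$ of the relevant subset of $P$ is
\[
\bigl(Y\cap\pi^{-1}(O)\bigr)\setminus\{z\in T\mid\pi(\gamma(z))\notin O\},
\]
because $\pi(\gamma(z))\in O$ implies $\pi(z)\in O$. This set is open in $Y$.

Condition (C1) is inherited from $Q$. Every open subset of $P$ corresponds to an open subset of $Y^\circ$, and hence of $Q$. This gives (C2), and also gives (C3) for points $q\in Q$.

It remains to check (C3) for $q\in P$. Regard $q$ as a point of $Y^\circ$. Step 2 provides a box $D_0=Q\cap([v]\times(t_1,t_2))\subseteq Y^\circ$ around $q$, with $t_1>\frac14$ and $D_0\rightsquigarrow V$. The set $T_0:=\gamma^{-1}(D_0)$ is clopen in $T$, since $\gamma$ has constant height. Choose a rational $t_0\in(\frac14,t_1)$, and let
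\[
D_1:=\{(c,t)\in Y\mid (c,\tfrac14)\in T_0,\ t<t_0\}.
\]
The set $D_0\sqcup D_1$ is open in $Y$ and is a union of equivalence classes. So its image $D$ is open in $P$, and the boundary points of $D$ have height $t_0$, $t_1$ or $t_2$. The identity on $D_0$ and the map $(c,t)\mapsto\gamma(c,\frac14)$ on $D_1$ induce a continuous map $\kappa\colon D\to D_0$ with $\pi\circ\kappa\le\pi$. Precomposing with $\kappa$ shows that $D\rightsquigarrow V$.
\end{proof}

\section{Subhomogeneous Limits}\label{sec:limits}

Throughout this section, $Q$ is any comb over $X$. The algebra $C_0(Q)$ has too many ideals, since we only want those of the form $C_0(\pi^{-1}(O))$. We remove the others by forcing one inclusion of ideals at a time, in the manner of the local criterion of Effros, Handelman and Shen \cite{EHS}.

\subsection{Stages}

\begin{definition}[Stage]\label{def:stage}
A \emph{stage} consists of a separable $C^*$-algebra $B\supseteq C_0(Q)$, a representation $\eps_q\colon B\to\End(\calH_q)$ for each $q\in Q$, and a finite union of slices $S\subseteq Q$, subject to the following conditions.
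\begin{enumerate}[label=(S\arabic*)]
\item The $\eps_q$ are irreducible, of bounded finite dimension. Every irreducible representation of $B$ is equivalent to exactly one of them.
\item For every $b\in B$, the set $\supp_B(b):=\{q\mid\eps_q(b)\neq0\}$ is open in $Q$.
\item The restriction of $\eps_q$ to $C_0(Q)$ is the direct sum of the evaluation $\ev_q$, of evaluations $\ev_p$ with $p\in S$ and $\pi(p)\le\pi(q)$, and possibly of a zero representation.
\item Let $Z$ be a compact subset of a slice disjoint from $S$. Then there are a Hermitian vector bundle $N$ over $Z$ and a $*$-homomorphism $B\to\Gamma(\End N)$ whose fibre at each $z\in Z$ is equivalent to $\eps_z$.
\item $\Prim(B)$ is a finite union of locally closed subsets, each homeomorphic to a subspace of $Q$.
\end{enumerate}
\end{definition}

The algebra $C_0(Q)$ is itself a stage, with $\eps_q=\ev_q$ and $S=\emptyset$. In general, (S1) identifies $\Prim(B)$ with $Q$ as a set. In particular, $a\in B$ lies in the ideal generated by $b\in B$ if and only if $\supp_B(a)\subseteq\supp_B(b)$.

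\begin{lemma}\label{lem:dim}
Every stage is subhomogeneous, of topological dimension at most one.
\end{lemma}

\begin{proof}
Subhomogeneity is (S1). A locally closed Hausdorff subset $Y\subseteq\Prim(B)$ is second countable and locally compact, and hence metrisable. By (S5), it is a finite union of locally closed subsets of dimension at most one. These are $F_\sigma$ in $Y$, so $\dim Y\le1$ by the countable sum theorem.
\end{proof}

\subsection{The Gluing Lemma}
Suppose that $D\rightsquigarrow V$. We would like every representation that sees a point $d\in D$ to see the point $\rho(d)\in V$ as well. So we add $\eps_{\rho(d)}$ to it as a direct summand, and adjoin enough compact operators to make the sum irreducible. The module we use resembles the first two terms of Pimsner's Fock module \cite{Pimsner}. We can stop after two terms because the representations being added are left unchanged.

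\begin{lemma}[Gluing Lemma]\label{lem:glue}
Let $B$ be a stage and let $D\rightsquigarrow V$. Then there is a stage $B'\supseteq B$ such that, for every $b\in B$:
\begin{enumerate}[label=(\roman*)]
\item $\supp_B(b)\subseteq\supp_{B'}(b)$;
\item if $V\subseteq\supp_B(b)$, then $C_0(D)$ lies in the ideal of $B'$ generated by $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a slice $L$ disjoint from $S$, a compact set $Z\subseteq V\cap L$, and a continuous map $\rho\colon D\to Z$ with $\pi\circ\rho\le\pi$. Put $S':=S\cup L$.

\subsubsection*{Step 1: The algebra}
Embed the bundle given by (S4) in a trivial bundle. This yields a $*$-homomorphism
\[
\sigma\colon B\longrightarrow C(Z,M_k)
\]
whose fibre at $z$ is equivalent to $\eps_z\oplus0$. Let $I:=\ker\sigma$. Every irreducible representation of $\sigma(B)$ occurs in the restriction of an irreducible representation of $C(Z,M_k)$ \cite[2.10.2]{Dixmier}. So (S1) gives
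\begin{equation}\label{eq:hull}
\eps_q(I)=0\quad\text{if }q\in Z,\qquad\qquad\eps_q(I)=\End(\calH_q)\quad\text{if }q\notin Z.
\end{equation}

Let $R$ be the closed linear span of $C_0(D)I$. It is a closed right ideal of $B$, and hence a Hilbert $B$-module. Left multiplication by $C_0(D)$ is non-degenerate on $R$, so it extends to $C_b(D)$. Thus $C_b(D,M_k)$ acts on $R^k$ by adjointable operators. Put $E:=B\oplus R^k$, and define an injective $*$-homomorphism
\[
\iota\colon B\longrightarrow\calL(E),\qquad\iota(b):=b\oplus\bigl(\sigma(b)\circ\rho\bigr).
\]
The submodule $EI=I\oplus R^k$ is invariant under $\calL(E)$. So the rank-one operators defined by its elements span, after closure, an ideal $J\cong\calK(I\oplus R^k)$ of $\calL(E)$. Define
\[
B':=\iota(B)+J.
\]
This is a separable $C^*$-algebra, and we identify $B$ with $\iota(B)$.

If $b\in I$, then $\iota(b)=b\oplus0\in J$. Conversely, if $\iota(b)\in J$, then $\iota(b)E\subseteq EI$, so $bB\subseteq I$ and $b\in I$. Hence
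\begin{equation}\label{eq:quot}
B'/J\cong B/I.
\end{equation}

\subsubsection*{Step 2: The representations}
Let $\eps'_q$ be the induced representation of $B'$ on $E\otimes_{\eps_q}\calH_q$. The map $a\otimes\xi\mapsto\eps_q(a)\xi$ identifies $R\otimes_{\eps_q}\calH_q$ with $\eps_q(R)\calH_q$. By \eqref{eq:hull}, this space is zero if $q\in Z$, and equals $\eps_q(C_0(D))\calH_q$ otherwise.

Let $d_1,\dots,d_m$ be the points of $D$ whose evaluations occur in $\eps_q|_{C_0(Q)}$, counted with multiplicity. We obtain
\begin{equation}\label{eq:restrict}
\eps'_q|_B\;\cong\;
\begin{cases}
\eps_q&\text{if }q\in Z,\\
\eps_q\oplus\eps_{\rho(d_1)}\oplus\dots\oplus\eps_{\rho(d_m)}\oplus0&\text{if }q\notin Z.
\end{cases}
\end{equation}
Moreover, $\dim\eps'_q\le(1+k)\dim\eps_q$.

\subsubsection*{Step 3: Conditions (S1), (S2), (S3) and (S5)}
The Hilbert $I$-module $I\oplus R^k$ is full. So the $\eps'_q$ with $q\notin Z$ restrict to a complete list, without repetitions, of the irreducible representations of $J$. The $\eps'_q$ with $q\in Z$ vanish on $J$. By \eqref{eq:hull}--\eqref{eq:restrict}, they form such a list for $B'/J$. This proves (S1).

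The same description shows that $\Prim(B')$ is the union of an open copy of $\Prim(I)$ and a closed copy of $\Prim(B/I)$. This proves (S5). For (S2), observe that
\[
\supp_{B'}(y)=\bigcup_{\xi,\eta\in E}\supp_B\bigl(\langle\xi,y\eta\rangle\bigr)\qquad(y\in B').
\]
Finally, (S3) follows from \eqref{eq:restrict} and (S3) for $B$, because $\rho(d_j)\in L$ and $\pi(\rho(d_j))\le\pi(d_j)\le\pi(q)$.

\subsubsection*{Step 4: Condition (S4)}
Let $Z_1$ be a compact subset of a slice $L_1$ disjoint from $S'$, so that $Z_1\cap Z=\emptyset$. Let $N$ be the bundle over $Z_1$ given by (S4) for $B$. The closed set $S\cup L_1$ misses the boundary of $D$, and so $D\cap(S\cup L_1)$ is compact. Choose $g\in C_0(D)$ equal to $1$ on this set.

For $z\in Z_1$, condition (S3) shows that $\eps_z(g)$ is the orthogonal projection onto $\eps_z(C_0(D))\calH_z$, which equals $\eps_z(R)\calH_z$. These subspaces therefore form a subbundle $gN\subseteq N$. A closed $C(Z_1)$-submodule of $\Gamma(N)$ is determined by its fibres, by a partition of unity argument. Hence
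\[
E\otimes_B\Gamma(N)\;\cong\;\overline{B\,\Gamma(N)}\oplus\bigl(\overline{R\,\Gamma(N)}\bigr)^k\;=\;\Gamma\bigl(N\oplus(gN)^k\bigr).
\]
The algebra $B'\subseteq\calL(E)$ acts on this module by bundle endomorphisms, with fibre $\eps'_z$ at $z$. This proves (S4), so $B'$ is a stage.

\subsubsection*{Step 5: Assertions (i) and (ii)}
Assertion (i) is immediate from \eqref{eq:restrict}. For (ii), let $V\subseteq\supp_B(b)$ and $a\in C_0(D)$, and suppose that $\eps'_q(a)\neq0$. If $q\in Z$, then $\eps'_q(b)\neq0$, since $Z\subseteq V$. If $q\notin Z$, then $m\ge1$ in \eqref{eq:restrict}, as otherwise $\eps'_q(a)=0$. In this case $\eps'_q(b)$ has the non-zero summand $\eps_{\rho(d_1)}(b)$. Thus $\supp_{B'}(a)\subseteq\supp_{B'}(b)$, as required.
\end{proof}

\subsection{Passing to the Limit}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We may assume that $X\neq\emptyset$. Take a comb $Q$ as in Theorem~\ref{thm:comb}.

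\subsubsection*{Step 1: The inductive system}
Let $\mathcal V$ be a countable base of $Q$. For each $V\in\mathcal V$, use (C3) and second countability to cover $\pi^{-1}(\up\pi(V))$ by countably many open sets $D$ with $D\rightsquigarrow V$. List all the resulting pairs as $(D_n,V_n)_{n\ge0}$, each occurring infinitely often.

Put $A_0:=C_0(Q)$, and obtain $A_{n+1}$ from $A_n$ by applying the Gluing Lemma~\ref{lem:glue} to $(D_n,V_n)$. Let $A$ be the inductive limit. Lemma~\ref{lem:dim} and Fact~\ref{fact:rank} give the assertions about dimension and rank.

For an open set $O\subseteq X$, let $\Psi_n(O)$ and $\Psi(O)$ be the ideals generated by $C_0(\pi^{-1}(O))$ in $A_n$ and in $A$ respectively. Then $\Psi(O)$ is the closure of $\bigcup_n\Psi_n(O)$, and $\Psi$ takes unions to joins. Write $\eps^n_q$ for the representations of the stage $A_n$. Since $O$ is an upper set, (S3) gives
\begin{equation}\label{eq:psi}
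\eps_q^n(\Psi_n(O))\neq0\iff\pi(q)\in O.
\end{equation}

\subsubsection*{Step 2: $\Psi$ is an order embedding}
Suppose that $O\not\subseteq O'$. By (C1), choose $q$ with $\pi(q)\in O\setminus O'$, and then $a\in C_0(\pi^{-1}(O))$ with $a(q)=1$. For every $n$, we have $\|\eps^n_q(a)\|\ge1$ by (S3), while $\eps^n_q$ annihilates $\Psi_n(O')$ by \eqref{eq:psi}. So $a$ has distance at least $1$ from each $\Psi_n(O')$. Hence $a\in\Psi(O)\setminus\Psi(O')$.

\subsubsection*{Step 3: $\Psi$ is surjective}
Let $b\in A_n$, and put $O:=\up\pi(\supp_{A_n}(b))$. This set is open by (S2) and (C2). We claim that
\begin{equation}\label{eq:principal}
\text{the ideal of $A$ generated by $b$ is }\Psi(O).
\end{equation}
By \eqref{eq:psi} and (S1), every irreducible representation of $A_n$ that annihilates $\Psi_n(O)$ also annihilates $b$. So $b\in\Psi_n(O)\subseteq\Psi(O)$.

Conversely, let $\pi(q)\in O$. There is $V\in\mathcal V$ with $V\subseteq\supp_{A_n}(b)$ and $\pi(q)\in\up\pi(V)$. Hence there is $m\ge n$ with $V_m=V$ and $q\in D_m$. By Lemma~\ref{lem:glue}(i), $V\subseteq\supp_{A_m}(b)$. By Lemma~\ref{lem:glue}(ii), $C_0(D_m)$ lies in the ideal of $A$ generated by $b$. The sets $D_m$ obtained in this way cover $\pi^{-1}(O)$, so that ideal contains $C_0(\pi^{-1}(O))$. This proves \eqref{eq:principal}.

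Every ideal of $A$ is the closure of the union of its intersections with the $A_n$. By \eqref{eq:principal}, it is therefore a join of ideals in the image of $\Psi$, and so lies in that image. Thus $\Psi$ is an isomorphism of lattices. Since $X$ and $\Prim(A)$ are both sober, they are homeomorphic.

\subsubsection*{Step 4: The compact case}
Suppose that $X$ is compact, and let $p\in A_0$ be the characteristic function of the compact open set $P$ from Theorem~\ref{thm:comb}. By \eqref{eq:principal}, the projection $p$ generates $\Psi(X)=A$. Hence $\Prim(pAp)\cong X$. The algebra $pAp$ is the limit of the corners $pA_np$, all with unit $p$. Each corner is subhomogeneous of topological dimension at most one, because its primitive ideal space is an open subset of $\Prim(A_n)$.
\end{proof}

\section{An Obstruction for Homogeneous Limits}\label{sec:AH}

Every homogeneous algebra has Hausdorff primitive ideal space. We now show that a trace of this property survives in inductive limits.

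\begin{proposition}\label{prop:obstruction}
Let $A$ be an inductive limit of $C^*$-algebras with Hausdorff primitive ideal spaces. Let $C\subseteq C'$ be compact open subsets of $\Prim(A)$, and let $W$ be an open set containing $C'\setminus C$. Then there is a compact open set $O$ with
\[
C'\setminus C\subseteq O\subseteq W.
\]
\end{proposition}

\begin{proof}
The hypothesis on the building blocks passes to quotients. So we may assume that they form an increasing family of subalgebras $A_n\subseteq A$ with dense union. We may also assume that $W\subseteq C'$. Let $I$ and $J$ be the ideals corresponding to $C$ and $W$, so that $I+J$ corresponds to $C'$.

\subsubsection*{Step 1: Descending to a building block}
The union of the $I\cap A_n$ is dense in $I$, and likewise for $J$. The sets $C$ and $C'\setminus C$ are compact. Taking finite sums and then using functional calculus, we find $n$ and positive contractions $b\in I\cap A_n$ and $a\in J\cap A_n$ such that
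\[
\|b(x)\|=1\text{ for }x\in C,\qquad\|a(x)\|=1\text{ for }x\in C'\setminus C.
\]
Put $a_1:=(a-\frac34)_+$ and $b_1:=(b-\frac34)_+$. Then $b_1$ generates $I$, while $a_1$ and $b_1$ together generate $I+J$. So we can choose $m\ge n$ such that $b$ is within $\frac14$ of the ideal of $A_m$ generated by $b_1$, and $a$ is within $\frac14$ of the ideal of $A_m$ generated by $a_1$ and $b_1$.

\subsubsection*{Step 2: A gap}
By Fact~\ref{fact:prim}, the functions $\alpha(y):=\|a(y)\|$ and $\beta(y):=\|b(y)\|$ are continuous on $\Prim(A_m)$. Step 1 gives the pointwise implications
\[
\beta\le\tfrac34\implies\beta\le\tfrac14,\qquad\qquad\max(\alpha,\beta)\le\tfrac34\implies\alpha\le\tfrac14.
\]
Therefore
\[
F:=\{\beta<\tfrac12\}\cap\{\alpha>\tfrac12\}=\{\beta\le\tfrac14\}\cap\{\alpha\ge\tfrac34\}
\]
is both open and compact. Let $M$ be the corresponding ideal of $A_m$, and put $O:=\{x\in\Prim(A)\mid M\not\subseteq x\}$.

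\subsubsection*{Step 3: Properties of $O$}
The open set $O$ is compact. Indeed, suppose $M$ lies in the closure of a directed union of ideals $J_\lambda$ of $A$. An element of $M$ has the same distance from $J_\lambda$ as from $M\cap J_\lambda$, so the ideals $M\cap J_\lambda$ have dense union in $M$. Since $F$ is compact, one of them equals $M$.

As $\alpha>0$ on $F$, the ideal $M$ lies in the ideal generated by $a$. Thus $O\subseteq W$. Finally, let $x\in C'\setminus C$. Then $b(x)=0$ and $\|a(x)\|=1$. So some primitive ideal $y\supseteq x\cap A_m$ of $A_m$ has $\beta(y)=0$ and $\alpha(y)=1$. This $y$ lies in $F$, whence $M\not\subseteq x$ and $x\in O$.
\end{proof}

\begin{example}\label{ex:interval}
Let $X:=[0,1]\cup\{*\}$. Its open sets are the usual open subsets $U\subseteq[0,1]$, together with the sets $U\cup\{*\}$ for those $U$ that contain $0$. This space is second countable, compact and locally compact. Its irreducible closed sets are the singletons $\{t\}$ with $t>0$, the singleton $\{*\}$, and $\{0,*\}=\overline{\{0\}}$. So $X$ is a Dini space.

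If $O\subseteq X$ is compact and open, then $O\cap[0,1]$ is compact and open in $[0,1]$. (Given an open cover of $O\cap[0,1]$, add $*$ to a member containing $0$ if necessary.) Hence the only compact open subsets of $X$ are $\emptyset$, $[0,1]$ and $X$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
In Example~\ref{ex:interval}, take $C=[0,1]$, $C'=X$ and $W=X\setminus\{1\}$. No compact open set contains $*$ and omits $1$, so the conclusion of Proposition~\ref{prop:obstruction} fails.
\end{proof}

\section{What the Lattice Remembers}\label{sec:final}

For the three classes of inductive limits, the picture is now as follows.
\[
\begin{array}{lcl}
\text{AF algebras}&\longleftrightarrow&\text{Dini spaces with a base of compact open sets \cite{BE}}\\
\text{AH algebras}&\longleftrightarrow&\text{a strictly intermediate class (Theorem~\ref{thm:B})}\\
\text{ASH algebras}&\longleftrightarrow&\text{all Dini spaces (Theorem~\ref{thm:A})}
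\end{array}
\]

\begin{discussion}
Theorems~\ref{thm:A} and~\ref{thm:B} turn on the same feature of subhomogeneous algebras. In the Gluing Lemma, as a point of $D$ approaches the boundary of $D$, its representation can break into several summands. One of them belongs to a point of $Z$, which may be far away in $Q$. The norm of an element can therefore drop suddenly, and this lets us impose a relation on $D$ without imposing it nearby. When the primitive ideal space is Hausdorff, norms vary continuously. Proposition~\ref{prop:obstruction} shows that certain relations then force extra compact open sets to exist.
\end{discussion}

Proposition~\ref{prop:obstruction} is only a necessary condition, and we have not determined the middle row of the table.

\begin{problem}
Give a topological characterisation of the primitive ideal spaces of AH algebras.
\end{problem}

Our construction also makes no attempt to control multiplicities, so it says little about $K$-theory or traces. For purely infinite algebras absorbing $\mathcal O_2$ there is nothing to control, since the separable, stable, nuclear ones are classified by their primitive ideal spaces \cite{Gabe}. For algebras of stable rank one, Theorem~\ref{thm:A} is only the first step of a range problem.

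\begin{problem}
Fix a Dini space $X$. Which ordered $K$-groups and cones of lower semicontinuous traces occur among the ASH algebras of stable rank one with primitive ideal space $X$?
\end{problem}

\end{document}
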